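\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{C}P^2}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wt}{\widetilde}

\title[Non-smoothable families from diagonalization]{Non-smoothable $\CP$-bundles and pseudo-isotopies from Donaldson's diagonalization for families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $\pi_1\Diff(X)\to\pi_1\Homeo(X)$ has cokernel of positive rank for every closed simply-connected definite smooth 4-manifold $X$ with $b_2(X)>0$. In particular, infinitely many smooth 6-manifolds are topological $\CP$-bundles over $S^2$ but admit no smooth submersion to $S^2$. The obstruction is the family version of Donaldson's diagonalization theorem, so no invariant of the smooth structure of $X$ is involved. We deduce that the smooth pseudo-isotopy space of every such $X$ has infinitely many components, that $X\times S^1$ has infinitely many exotic fibrations over the circle, and that a line in $\CP$ has a topological self-isotopy which cannot be smoothed. For $\#_n\CP$ we prove that diagonalization gives all rational relations among the characteristic numbers of smooth bundles over $S^2$, and that these relations disappear after one stabilization.
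\end{abstract}

\maketitle

\section{Introduction}

Gauge theory has produced many topological families of 4-manifolds that cannot be smoothed. Over the circle, the first examples came from the non-smoothable homeomorphisms of Friedman--Morgan \cite{FM88} and Donaldson \cite{Do90}. Kato--Konno--Nakamura \cite{KKN21} found non-smoothable bundles over tori whose total spaces are smoothable. Baraglia \cite{Ba21} then found such bundles for every closed simply-connected indefinite fiber with $|\sigma|>8$. Over $S^2$, Baraglia--Konno \cite{BK23} proved that $\pi_1\Diff(K3)\to\pi_1\Homeo(K3)$ is not surjective.

These arguments use the way in which a maximal positive subspace of $H^2$ twists over the base, and they need an indefinite fiber of large signature. In particular they do not apply to $\CP$. Two general results are available in the definite case. Lin--Xie \cite{LX23} proved by configuration space integrals that $\Diff(X)\to\Homeo(X)$ is never a weak equivalence for a compact orientable 4-manifold. Very recently, Kang--Park--Taniguchi \cite{KPT26} detected an exotic diffeomorphism of every homotopy 4-sphere. To our knowledge, the following questions have remained open for $\CP$, and for all other closed simply-connected definite 4-manifolds $X$ with $b_2(X)>0$.
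\begin{itemize}
\item If a topological $X$-bundle over $S^2$ has smoothable total space, is it isomorphic to a smooth bundle?
\item Does Cerf's pseudo-isotopy theorem \cite{Ce70} hold for $X$?
\end{itemize}

The purpose of this article is to answer both questions in the negative for every such $X$. Our starting point is the method of Konno--Mallick--Taniguchi \cite{KMT24} for detecting exotic surfaces. They begin with a diffeomorphism whose effect can be undone by a topological isotopy. A smooth isotopy with the same effect would close up to a smooth family that violates a family diagonalization theorem, so no 4-manifold invariant has to be computed. Their diffeomorphisms come from corks. We apply the same reasoning to diffeomorphisms of $X\times I$, which we obtain from surgery on 6-manifolds.

The constraint that we use is due to Baraglia \cite{Ba21}, who applied it in \cite{Ba23} to compute characteristic classes of \emph{smooth} families of definite 4-manifolds. That is the closest earlier work. Our contribution is the construction of families that violate the constraint, the consequences below, and the sharpness statements.

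Throughout, $X$ is a closed, oriented, simply-connected smooth 4-manifold.

\subsection{Non-smoothable families and Donaldson's diagonalization}

\begin{defi}
A topological $X$-bundle over $S^2$ is \emph{smoothable} if its clutching loop lies in the image of $\pi_1\Diff(X)\to\pi_1\Homeo(X)$.
\end{defi}

The simplest case of our result can be stated in terms of total spaces.

\begin{theo}\label{thm:CP2}
There are infinitely many pairwise non-homeomorphic closed smooth 6-manifolds, each of which is the total space of a topological $\CP$-bundle over $S^2$ and admits no smooth submersion to $S^2$.
\end{theo}

The conclusion excludes all smooth fibers, including any exotic $\CP$ that may exist. This is possible because diagonalization applies to every smooth structure. For a general definite fiber we have the following.

\begin{theo}\label{thm:main}
Suppose that $X$ is definite with $b_2(X)=n\geq1$, and put $r=n+\binom n3$. Then $\pi_1\Homeo(X)$ has a subgroup isomorphic to $\Z^r$ which injects into the cokernel of
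\[
\pi_1\Diff(X)\longrightarrow\pi_1\Homeo(X).
\]
All bundles in this subgroup have smoothable total space.
\end{theo}

\begin{rem}
These classes have infinite order in the cokernel. Hence they cannot be explained by the Kirby--Siebenmann invariant or by any other torsion obstruction.
\end{rem}

\subsection{Pseudo-isotopies and exotic fibrations}

A \emph{pseudo-isotopy} of $X$ is an automorphism of $X\times I$ that is the identity on $X\times\{0\}$. We write $C^{\mathrm{Diff}}(X)$ and $C^{\mathrm{Top}}(X)$ for the groups of smooth and topological ones. Cerf proved that the smooth group is connected for closed simply-connected manifolds of dimension at least five. In dimension four, Ruberman's exotic diffeomorphisms \cite{Ru98} show that this fails for some indefinite manifolds.

\begin{theo}\label{thm:pseudo}
For $X$ and $r$ as in Theorem~\ref{thm:main}, the group $\pi_0C^{\mathrm{Diff}}(X)$ contains $\Z^r$.
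\end{theo}

An exotic diffeomorphism of a homotopy 4-sphere is pseudo-isotopic to the identity \cite{Kr79}. Thus Theorem~\ref{thm:pseudo} and \cite{KPT26} together show that Cerf's theorem fails for every closed simply-connected definite 4-manifold.

\begin{rem}
Our pseudo-isotopies are the identity at both ends. They do not give an exotic diffeomorphism of $\CP$, and we do not decide whether one exists.
\end{rem}

They do give exotic objects that are related by a diffeomorphism, as the surfaces of \cite{KMT24} are.

\begin{defi}
Two smooth fibrations $p,q\colon X\times S^1\to S^1$ are \emph{equivalent} if $q=p\circ h$ for a diffeomorphism $h$. They are \emph{smoothly isotopic} if $h$ can be chosen smoothly isotopic to the identity. They are \emph{topologically isotopic} if $q=p\circ h$ for a homeomorphism $h$ that is topologically isotopic to the identity.
\end{defi}

\begin{theo}\label{thm:fib}
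For $X$ as in Theorem~\ref{thm:main}, there are infinitely many smooth fibrations $X\times S^1\to S^1$ which are equivalent and topologically isotopic to the projection, and no two of which are smoothly isotopic.
\end{theo}

\subsection{Non-smoothable isotopies of a line}

A loop in $\Homeo(\CP)$ moves a projective line through locally flat spheres and returns it to its initial position. We say that a loop $\alpha_t$ is \emph{smooth along a line} if its restriction to a closed tubular neighborhood of some line is a smooth isotopy. Our loops cannot be smoothed even in this weak sense.

\begin{theo}\label{thm:line}
There is a loop in $\Homeo(\CP)$, no non-zero power of which is homotopic to a loop that is smooth along a line.
\end{theo}

\subsection{Sharpness and stabilization}

In Section~\ref{sec:numbers} we collect the rational characteristic numbers of an $X$-bundle over $S^2$ into an element $\kappa$ of a vector space $W(X)$ of dimension $\binom{b_2(X)+2}{3}$. For definite $X$, diagonalization is expressed by a linear map $\Lambda$ of rank $r$ on $W(X)$.

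\begin{theo}\label{thm:sharp}
The classes $\kappa$ of topological $X$-bundles over $S^2$ span $W(X)$ for every $X$. For smooth bundles the following hold.
\begin{enumerate}
\item[(i)] The classes of smooth $\#_n\CP$-bundles span exactly $\ker\Lambda$, which has dimension $n(n-1)$.
\item[(ii)] If $\sigma(X)\neq0$, the classes of smooth $X\#(S^2\times S^2)$-bundles span all of $W(X\#(S^2\times S^2))$.
\end{enumerate}
\end{theo}

\medskip
\noindent\textbf{Organization.}
Section~\ref{sec:prelim} recalls the results that we need from gauge theory and from topological pseudo-isotopy theory. Section~\ref{sec:numbers} defines $\kappa$ and states the obstruction. Section~\ref{sec:diffeo} constructs diffeomorphisms of $X\times I$ with prescribed $\kappa$. The theorems above are proved in Section~\ref{sec:proofs}.

\section{Preliminaries: Family diagonalization over $S^2$ and pseudo-isotopies}\label{sec:prelim}

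Write $Q(x)=\langle x^2,[X]\rangle$ for $x\in H^2(X)$, and $\sigma=\sigma(X)$. If $X$ is definite, Donaldson's theorem \cite{Do83} gives a diagonal basis $e_1,\dots,e_n$ of $H^2(X;\Z)$. We then put
\[
\mathcal C=\{\epsilon_1e_1+\dots+\epsilon_ne_n\mid \epsilon_i=\pm1\}.
\]
Every $c\in\mathcal C$ is characteristic and satisfies $Q(c)=\sigma$. On a closed oriented 6-manifold, we identify classes of degree six with their values on the fundamental class.

The following is a special case of Baraglia's constraint \cite{Ba21,Ba23}. We recall how it follows from the family Bauer--Furuta map.

\begin{theo}\label{thm:diag}
Let $X$ be definite and let $E\to S^2$ be a smooth $X$-bundle. If $\wt c\in H^2(E;\Z)$ is a lift of $w_2(E)$ whose restriction to a fiber lies in $\mathcal C$, then
\[
\wt c^{\,3}-p_1(E)\,\wt c=0.
\]
\end{theo}

\begin{proof}
The statement does not depend on the orientation, so assume $b^+(X)=0$. The tangent bundle of $E$ is stably isomorphic to the vertical tangent bundle. Hence $\wt c$ is the first Chern class of a family of spin$^c$ structures. The index $D\in K(S^2)$ of the family of Dirac operators has rank $(Q(c)-\sigma)/8=0$, where $c$ is the restriction of $\wt c$. The family index theorem gives
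\[
\langle c_1(D),[S^2]\rangle=\tfrac1{48}\bigl(\wt c^{\,3}-p_1(E)\,\wt c\bigr).
\]

Finite-dimensional approximation of the Seiberg--Witten equations \cite{BK22} gives a fiberwise $S^1$-map of sphere bundles
\[
f\colon S^{V\oplus U}\longrightarrow S^{V'\oplus U'}
\]
over $S^2$. Here $V,V'$ are complex bundles with $V-V'=D$, and $S^1$ acts on them by scalars. It acts trivially on the real bundles $U,U'$. Since $b^+(X)=0$, the map of fixed points is induced by an isomorphism $U\cong U'$.

The ranks of the two sides agree, so $f$ pulls the equivariant Thom class back to an integer multiple of the equivariant Thom class. Restricting to fixed points, we obtain $e_{S^1}(V')=\beta\,e_{S^1}(V)$ in $H^*(S^2)[u]$ for some $\beta\in\Z$. If $k$ is the common rank, this reads
\[
u^k+c_1(V')u^{k-1}=\beta\bigl(u^k+c_1(V)u^{k-1}\bigr).
\]
Thus $\beta=1$ and $c_1(D)=0$.
\end{proof}

On the topological side we use the following theorem of Perron and Quinn, whose proof was completed in \cite{GGHKP}.

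\begin{theo}[\cite{Pe86,Qu86,GGHKP}]\label{thm:PQ}
For a closed simply-connected 4-manifold $X$, the group $C^{\mathrm{Top}}(X)$ is path-connected.
\end{theo}

Let $\Diff_\partial(X\times I)$ be the group of diffeomorphisms that are the identity near the boundary. Its group of components is abelian, since any two elements can be isotoped to have disjoint supports. As usual, smooth pseudo-isotopies are taken to be products near both ends. Fix a smooth function $\chi\colon I\to I$ equal to $0$ near $0$ and to $1$ near $1$. The \emph{trace} of a loop $\alpha$ of automorphisms of $X$, based at the identity, is
\[
\hat\alpha(x,t)=(\alpha_{\chi(t)}(x),t).
\]

\begin{lem}\label{lem:trace}
Every $F\in\Diff_\partial(X\times I)$ is topologically isotopic rel boundary to the trace of a loop in $\Homeo(X)$. If $F$ is trivial in $\pi_0C^{\mathrm{Diff}}(X)$, then it is smoothly isotopic rel boundary to the trace of a loop in $\Diff(X)$.
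\end{lem}

\begin{proof}
Let $F_s$ be a path of pseudo-isotopies from $\id$ to $F$ in the relevant category. In the topological case it is provided by Theorem~\ref{thm:PQ}. The restrictions $\alpha_s=F_s|_{X\times\{1\}}$ form a loop. Put $A_s(x,t)=(\alpha_{s\chi(t)}(x),t)$. Then $F_s\circ A_s^{-1}$ is an isotopy rel boundary from $\id$ to $F\circ\hat\alpha^{-1}$.
\end{proof}

\section{Characteristic numbers of families}\label{sec:numbers}

The numbers below are those that appear in the classification of simply-connected 6-manifolds by Wall \cite{Wa66} and Jupp \cite{Ju73}. We use that rational Pontryagin classes are defined for topological manifolds, and are natural under open embeddings and under restriction to the boundary \cite{KS77}.

\subsection{The homomorphism $\kappa$}

Call a homeomorphism $\phi$ of $X\times S^1$ a \emph{clutching map} if it acts trivially on cohomology. An automorphism of $X\times I$ rel boundary gives a clutching map, and so does a loop in $\Homeo(X)$ through its trace. Put
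\[
E_\phi=(X\times D^2)\cup_\phi-(X\times D^2).
\]
We identify $X$ with $X\times\{0\}$ in the first copy, and let $y\in H^2(E_\phi;\Z)$ be its Poincar\'e dual. Since $H^1(X)=0$, the cohomology sequence of $E_\phi$ and the first copy gives
\[
0\longrightarrow\Z y\longrightarrow H^2(E_\phi;\Z)\longrightarrow H^2(X;\Z)\longrightarrow0.
\]
Set $H=H^2(X;\Q)$. Choose a linear splitting $x\mapsto\wt x$ over $\Q$, and define a cubic form and a linear form on $H$ by
\[
m(x)=\wt x^{\,3},\qquad P(x)=p_1(E_\phi)\,\wt x.
\]
We have $y^2=0$, $\wt x^{\,2}y=Q(x)$ and $p_1(E_\phi)\,y=3\sigma$. Therefore replacing $\wt x$ by $\wt x+a(x)y$, with $a\in H^*$, adds $(3aQ,3\sigma a)$ to $(m,P)$.

\begin{defi}
We put
\[
W(X)=\frac{\mathrm{Sym}^3H^*\oplus H^*}{\{(3aQ,\,3\sigma a)\mid a\in H^*\}},\qquad \kappa(\phi)=[m,P]\in W(X).
\]
For a loop $\alpha$, or the bundle that it defines, we write $\kappa(\alpha)$ for $\kappa(\hat\alpha)$.
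\end{defi}

Note that $\dim W(X)=\dim\mathrm{Sym}^3H^*=\binom{b_2(X)+2}{3}$.

\begin{lem}\label{lem:hom}
The class $\kappa(\phi)$ depends only on the topological isotopy class of $\phi$, and $\kappa(\phi\psi)=\kappa(\phi)+\kappa(\psi)$.
\end{lem}

\begin{proof}
An isotopy of clutching maps gives a homeomorphism of the glued manifolds that is the identity on the first copy of $X\times D^2$. This proves the first claim.

For the second, let $N_0,N_1,N_2$ be copies of $X\times D^2$ whose boundaries are identified with $X\times S^1$ by $\id$, $\phi$ and $\phi\psi$. Attach the manifolds $N_i\times I$ to the product of $X\times S^1$ with a hexagon, along three alternate sides. The result is an oriented topological bordism from $E_\phi\sqcup E_\psi$ to $E_{\phi\psi}$. Each $H^2(N_i)\to H^2(X\times S^1)=H^2(X)$ is the standard isomorphism. By the Mayer--Vietoris sequence, every $x\in H$ therefore extends over the bordism, and we may choose the extensions linearly. They restrict to splittings on the three boundary components. The numbers $m(x)$ and $P(x)$ vanish on a boundary, so they add.
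\end{proof}

We also need a formula for fiberwise connected sums. Suppose that an $X$-bundle $E\to S^2$ contains a trivialized 4-ball subbundle. Every $x\in H$ has a unique lift that vanishes on this subbundle. We call the resulting pair $(m,P)$ \emph{normalized}.

\begin{lem}\label{lem:sum}
For $i=1,2$, let $E_i$ be an $X_i$-bundle over $S^2$ with a trivialized ball subbundle and normalized pair $(m_i,P_i)$. Then their fiberwise connected sum has
\[
\kappa=[m_1+m_2,\,P_1+P_2]\in W(X_1\#X_2).
\]
Here forms on $H^2(X_i)$ are extended by zero on the other summand.
\end{lem}

\begin{proof}
A normalized lift comes from a compactly supported class on the complement of the ball subbundle. This complement is an open subset both of $E_i$ and of the sum, and $m_i$ and $P_i$ can be computed on it. Extension by zero gives a splitting for the sum. The two complements are disjoint there, so all mixed products vanish.
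\end{proof}

\subsection{The obstruction}

Suppose now that $X$ is definite with $b_2(X)=n$. For $c\in\mathcal C$, define
\[
\Lambda_c[m,P]=\tfrac1{48}\bigl(m(c)-P(c)\bigr).
\]
This is well defined on $W(X)$ because $Q(c)=\sigma$. Let $\Lambda\colon W(X)\to\Q^{\mathcal C}$ be the map with components $\Lambda_c$. We abbreviate $\Lambda(\kappa(\phi))$ to $\Lambda(\phi)$.

\begin{prop}\label{prop:obs}
The map $\Lambda$ has rank $r=n+\binom n3$. If a clutching map $\phi$ is topologically isotopic to a diffeomorphism that commutes with the projection to $S^1$, then $\Lambda(\phi)=0$.
\end{prop}

\begin{proof}
Identify $\mathcal C$ with $\{\pm1\}^n$. The image of $\Lambda$ consists of the restrictions of sums of cubic and linear forms. Since $\epsilon_i^2=1$, it is spanned by the functions $\epsilon_i$ and $\epsilon_i\epsilon_j\epsilon_k$ with $i<j<k$. These are distinct characters of $\{\pm1\}^n$, hence linearly independent. This gives the rank.

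For the second claim, Lemma~\ref{lem:hom} allows us to assume that $\phi$ is itself such a diffeomorphism. Then $E_\phi$ is a smooth bundle over $S^2$. Any integral lift of $c\in\mathcal C$ reduces to $w_2(E_\phi)$ or to $w_2(E_\phi)+y$. After adding $y$ if necessary, it satisfies the hypothesis of Theorem~\ref{thm:diag}. Hence $\Lambda_c(\phi)=0$.
\end{proof}

\section{Diffeomorphisms out of spin 6-manifolds}\label{sec:diffeo}

We now show that nothing restricts $\kappa$ rationally when the diffeomorphism is not required to preserve the levels of $X\times I$. In this section $X$ need not be definite.

\begin{prop}\label{prop:realize}
Let $V$ be a closed simply-connected spin 6-manifold with torsion-free homology and $H_3(V)=0$. Let $\varphi\colon H^2(X;\Z)\to 2H^2(V;\Z)$ be a homomorphism. Then there are $F\in\Diff_\partial(X\times I)$ and an integral splitting for $E_F$ such that
\[
m(x)=\varphi(x)^3,\qquad P(x)=p_1(V)\,\varphi(x).
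\]
\end{prop}

\begin{proof}
Write $X\times S^2$ as a union of two copies of $X\times D^2$. Form the connected sum with $V$ in the interior of the second copy, and call the resulting piece $N_0=(X\times D^2)\#V$. We shall change $N_0$ by surgery into a new copy of $X\times D^2$.

\emph{Step 1: the surgeries.}
Let $\varphi^T\colon H_2(V)\to 2H_2(X)$ be the transpose of $\varphi$, and let $v_1,\dots,v_k$ be a basis of $H_2(V)$. Put
\[
s_i=v_i-\varphi^T(v_i)\in H_2(N_0)=H_2(X)\oplus H_2(V).
\]
Since $N_0$ is a simply-connected 6-manifold, the $s_i$ are represented by disjoint embedded 2-spheres in its interior. We have $w_2(s_i)=0$, because $V$ is spin and $\varphi^T(v_i)$ is divisible by two. Thus the spheres have trivial normal bundles. Let $N'$ be the complement of their open tubular neighborhoods, and let
\[
N_1=N'\cup\bigsqcup_{i=1}^k D^3\times S^3
\]
be the result of surgery. Both $N'$ and $N_1$ are simply-connected, and $\partial N_1=X\times S^1$.

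\emph{Step 2: the homology of $N_1$.}
By the Thom isomorphism, $H_j(N_0,N')$ is $\Z^k$ for $j=4,6$ and is zero otherwise. The map
\[
H_4(N_0)=\Z[X]\oplus H_4(V)\longrightarrow H_4(N_0,N')=\Z^k
\]
records the intersection numbers with the $s_i$. It vanishes on $[X]$, which is carried by the boundary. On $H_4(V)$ it is an isomorphism by Poincar\'e duality. It follows that
\[
H_2(N')=H_2(N_0),\qquad H_3(N')=0,\qquad H_4(N')=\Z[X].
\]
The group $H_j(N_1,N')$ is $\Z^k$ for $j=3,6$ and is zero otherwise. The boundary map $H_3(N_1,N')\to H_2(N')$ sends a basis to the classes $s_i$, which form a basis of a complement to $H_2(X)$. Hence
\[
H_2(N_1)=H_2(X),\qquad H_3(N_1)=0,\qquad H_4(N_1)=\Z[X].
\]
Finally, $H_5(N_1)\cong H^1(N_1,\partial N_1)=0$ and $H_6(N_1)=0$, since $N_1$ is simply-connected with non-empty connected boundary. Thus the inclusion $X\times\{\mathrm{pt}\}\to N_1$ is a homology equivalence. By Whitehead's theorem it is a homotopy equivalence.

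\emph{Step 3: the diffeomorphism.}
Write $S^1=\partial(I\times I)$. By Step 2, $N_1$ is a 6-dimensional simply-connected $h$-cobordism from $X\times I\times\{0\}$ to $X\times I\times\{1\}$, with a given product structure along the sides. The relative $h$-cobordism theorem gives a diffeomorphism $N_1\cong X\times I\times I$ that is the identity near the bottom and the sides. Its restriction to the top lies in $\Diff_\partial(X\times I)$. Consequently
\[
E=(X\times D^2)\cup N_1
\]
is diffeomorphic to $E_F$ for some $F\in\Diff_\partial(X\times I)$, by a diffeomorphism that is the identity on the first copy of $X\times D^2$.

\emph{Step 4: the characteristic numbers.}
For $x\in H^2(X;\Z)$, consider the class $x+\varphi(x)$ on $(X\times S^2)\#V$. It vanishes on every $s_i$, so it extends over the trace of the surgeries. These extensions restrict to a splitting $x\mapsto\wt x$ for $E$. By bordism invariance, $m$ and $P$ can be computed on $(X\times S^2)\#V$. The summand $X\times S^2$ contributes zero, since $x$ and $p_1$ are pulled back from $X$. The summand $V$ contributes the stated values.
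\end{proof}

\begin{cor}\label{cor:span}
The classes $\kappa(F)$, for $F\in\Diff_\partial(X\times I)$, span $W(X)$.
\end{cor}

\begin{proof}
Let $a_1,a_2,a_3$ be integral linear forms on $H^2(X;\Z)$. First take $V=S^2\times S^2\times S^2$, with standard generators $y_1,y_2,y_3$ of $H^2$, and $\varphi=2(a_1y_1+a_2y_2+a_3y_3)$. This gives
\[
(m,P)=(48\,a_1a_2a_3,\,0).
\]
Next take $V=S^2\times K3$ and $\varphi=2a_1y_1$, where $y_1$ is the generator pulled back from $S^2$. Since $p_1(K3)=-48$, this gives
\begin{equation}\label{eq:K3}
(m,P)=(0,\,-96\,a_1).
\end{equation}
These pairs span $\mathrm{Sym}^3H^*\oplus H^*$.
\end{proof}

\section{Proofs of main theorems}\label{sec:proofs}

\subsection{Non-smoothable bundles, pseudo-isotopies and fibrations}

Let $X$ be definite with $b_2(X)=n\ge1$. By Corollary~\ref{cor:span} and Proposition~\ref{prop:obs}, we can choose $F_1,\dots,F_r\in\Diff_\partial(X\times I)$ such that $\Lambda(F_1),\dots,\Lambda(F_r)$ are linearly independent. Let $G$ be the subgroup of the abelian group $\pi_0\Diff_\partial(X\times I)$ that they generate. By Lemma~\ref{lem:hom}, $G\cong\Z^r$ and $\Lambda$ is injective on $G$.

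\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:trace}, each $F_i$ is topologically isotopic to the trace of a loop $\alpha_i$ in $\Homeo(X)$. For $k_1,\dots,k_r\in\Z$, put $\alpha=\sum k_i\alpha_i\in\pi_1\Homeo(X)$ and $F=F_1^{k_1}\cdots F_r^{k_r}$. The trace of $\alpha$ is topologically isotopic to $F$. Thus the total space of the bundle defined by $\alpha$ is homeomorphic to the smooth manifold $E_F$, and
\[
\Lambda(\alpha)=\sum k_i\Lambda(F_i).
\]
If $\alpha$ comes from $\pi_1\Diff(X)$, then $\Lambda(\alpha)=0$ by Proposition~\ref{prop:obs}, so all $k_i$ vanish. Hence the $\alpha_i$ generate a copy of $\Z^r$ that injects into the cokernel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CP2}]
Let $e$ generate $H^2(\CP;\Z)$, and let $k\geq1$. Apply \eqref{eq:K3} with $a_1(e)=k$, and call the resulting smooth 6-manifold $E_k$. By Lemma~\ref{lem:trace} it is homeomorphic to the total space of a topological $\CP$-bundle over $S^2$. It is simply-connected with Euler characteristic $6$. The group $H^2(E_k;\Z)$ has a basis $x,y$ with
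\[
x^3=0,\qquad x^2y=1,\qquad y^2=0,\qquad p_1\,x=-96k,\qquad p_1\,y=3.
\]
We have $(ax+by)^3=3a^2b$. So $\pm x$ are the only primitive classes with zero cube and non-zero square, and $|p_1\,x|$ is a topological invariant. The $E_k$ are therefore pairwise non-homeomorphic.

Suppose that $E_k$ admits a submersion to $S^2$. By Ehresmann's theorem it is a smooth bundle with connected fiber $X'$, and $X'$ has Euler characteristic $3$. The pull-back of the generator of $H^2(S^2)$ has square zero, so it equals $jy$ for some $j\in\Z$. The homotopy sequence of the bundle gives $\pi_1(X')=\Z/j$, and the signature theorem gives
\[
3\sigma(X')=p_1\cdot jy=3j.
\]
If $j=0$, then $b_1(X')=1$, $b_2(X')=3$ and $\sigma(X')=0$. This is impossible, as $b_2\equiv\sigma \bmod 2$. If $j\neq0$, then $b_1(X')=0$ and $b_2(X')=1$, which forces $j=\pm1$.

Thus $X'$ is simply-connected and definite of rank one, and $x$ restricts to a class of square $\pm1$ on it. One of $x$ and $x+y$ is a lift of $w_2(E_k)$. For both of these classes, $\wt c^{\,3}-p_1\wt c=96k\neq0$. This contradicts Theorem~\ref{thm:diag} for the fiber $X'$.
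\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pseudo}]
Suppose that $F\in G$ is trivial in $\pi_0C^{\mathrm{Diff}}(X)$. By Lemma~\ref{lem:trace} it is isotopic to the trace of a smooth loop. Then $\Lambda(F)=0$ by Proposition~\ref{prop:obs}, so $F$ is trivial in $G$. Hence $G$ injects into $\pi_0C^{\mathrm{Diff}}(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fib}]
Regard $F=F_1$ as a diffeomorphism of $X\times S^1$. Let $p$ be the projection to $S^1$, and put $p_k=p\circ F^k$. These fibrations are equivalent to $p$ by definition. By Lemma~\ref{lem:trace} we can write $F^k=\hat\alpha\circ h$, where $\hat\alpha$ is a trace and $h$ is topologically isotopic to the identity. Then $p_k=p\circ h$, so $p_k$ is topologically isotopic to $p$.

Suppose that $p_j=p_k\circ h'$, with $h'$ smoothly isotopic to the identity. Then $F^j\circ h'^{-1}\circ F^{-k}$ commutes with $p$ and is isotopic to $F^{j-k}$. Proposition~\ref{prop:obs} gives $(j-k)\Lambda(F)=0$, so $j=k$.
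\end{proof}

\subsection{Non-smoothable isotopies of a line}

A loop that is smooth along a line leaves an error term in the diffeomorphism group of the 4-ball. We cancel this error against a second copy of itself in $\CP\#\CP$.

\begin{proof}[Proof of Theorem~\ref{thm:line}]
There is a loop in $\Homeo(\CP)$ with $\Lambda_e\neq0$, by the proof of Theorem~\ref{thm:main}. Since $\Lambda_e$ is additive, it suffices to show that $\Lambda_e(\alpha)=0$ for every loop $\alpha$ that is smooth along a line.

Let $N$ be a tubular neighborhood of a line on which $\alpha_t$ is a smooth isotopy. The closure $B$ of its complement is a 4-ball. Fix a small ball $D$ in the interior of $N$. The space of orientation-preserving embeddings $D\to\CP$ is homotopy equivalent to the oriented frame bundle. This is simply-connected, because $\CP$ is simply-connected and not spin. By isotopy extension, there is a null-homotopic smooth loop $\delta_t$ in $\Diff(\CP)$ that agrees with $\alpha_t$ on $D$. Replacing $\alpha_t$ by $\delta_t^{-1}\alpha_t$, we may assume that $\alpha_t$ fixes $D$ pointwise.

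Extend $\alpha_t|_N$ to a smooth ambient isotopy $g_t$ with $g_0=\id$. Then $g=g_1$ is supported in $B$. The formula $A_t=g\,g_t^{-1}\alpha_t$ defines a path from $g$ to $\id$ through homeomorphisms supported in $B$. As a loop of homeomorphisms fixing $D$, we have
\[
\alpha\simeq g_\bullet*A,
\]
where $*$ denotes concatenation.

Form $Z=\CP\#\CP$ using $D$, and let $s$ be the orientation-preserving diffeomorphism that exchanges the two summands. We use superscripts $(1)$ and $(2)$ for copies of the above objects in the two summands, with maps extended by the identity. By the disc theorem, there is a smooth ambient isotopy $k_t$ of $Z$ with $k_0=\id$ and $k_1=s$ on $B^{(1)}$. Then $\mu_t=k_t\,g^{(1)}k_t^{-1}$ is a smooth path from $g^{(1)}$ to $g^{(2)}$. Therefore
\[
\gamma=g_\bullet^{(1)}*\mu*\overline{g_\bullet^{(2)}}
\]
is a loop in $\Diff(Z)$, where the bar denotes the reversed path.

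The square $(u,t)\mapsto k_t\,A^{(1)}_u\,k_t^{-1}$ shows that $\mu\simeq A^{(1)}*\overline{A^{(2)}}$ in $\Homeo(Z)$. Hence
\[
\gamma=\alpha^{(1)}-\alpha^{(2)}\quad\text{in }\pi_1\Homeo(Z).
\]
The bundle defined by $\alpha^{(i)}$ is the fiberwise sum of the bundle defined by $\alpha$ with a product bundle. For $c=\epsilon_1e^{(1)}+\epsilon_2e^{(2)}$, Lemma~\ref{lem:sum} gives $\Lambda_c(\alpha^{(i)})=\epsilon_i\Lambda_e(\alpha)$. Taking $c=e^{(1)}-e^{(2)}$ and applying Proposition~\ref{prop:obs} to the definite manifold $Z$, we obtain
\[
0=\Lambda_c(\gamma)=2\Lambda_e(\alpha).\qedhere
\]
\end{proof}

\subsection{Smooth bundles and stabilization}

We obtain smooth bundles by letting one connected summand travel over a 2-sphere in the other.

\begin{lem}\label{lem:move}
Let $X=X_1\#X_2$, and write $Q=Q_1+Q_2$ and $\sigma=\sigma_1+\sigma_2$ accordingly. For every homomorphism $\ell\colon H^2(X_1;\Z)\to2\Z$, there is a smooth $X$-bundle over $S^2$ with
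\[
\kappa=[3\ell Q_2,\,3\sigma_2\ell].
\]
\end{lem}

\begin{proof}
Choose a smooth map $f\colon S^2\to X_1$ with $\langle x,f_*[S^2]\rangle=\ell(x)$ for all $x$. Its homology class is divisible by two, so $f^*TX_1$ is trivial. Hence a neighborhood of the graph of $f$ is a trivialized ball subbundle of $X_1\times S^2$. The normalized lift of $x$ is $x-\ell(x)y$, so the normalized pair is $(-3\ell Q_1,-3\sigma_1\ell)$.

Take the fiberwise sum with $X_2\times S^2$, using a constant ball in the latter. The normalized pair of this second bundle is zero. By Lemma~\ref{lem:sum}, the sum has
\[
\kappa=[-3\ell Q_1,\,-3\sigma_1\ell]=[3\ell Q_2,\,3\sigma_2\ell].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The statement about topological bundles follows from Corollary~\ref{cor:span} and Lemma~\ref{lem:trace}.

(i) By Proposition~\ref{prop:obs}, the classes of smooth bundles lie in $\ker\Lambda$, and
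\[
\dim\ker\Lambda=\binom{n+2}3-n-\binom n3=n(n-1).
\]
Let $x_1,\dots,x_n$ be the coordinates on $H$ given by the summands of $\#_n\CP$. For $i\neq j$, apply Lemma~\ref{lem:move} with $X_2$ the $i$-th summand and $\ell=2x_j$. This gives the class $[6x_i^2x_j,\,6x_j]$. The cubic forms $x_i^2x_j$ with $i\ne j$ are linearly independent modulo $Q\cdot H^*$, because $aQ$ contains some monomial $x_j^3$ whenever $a\neq0$. So these $n(n-1)$ classes span $\ker\Lambda$.

(ii) Put $Z=X\#(S^2\times S^2)$ and $b=b_2(Z)\geq3$. Now let $H$ and $Q$ refer to $Z$. Let $\Delta$ be the Laplacian of $Q$, and let $\mathcal H$ be the space of cubic forms annihilated by $\Delta$. Since $\Delta(aQ)=(2b+4)a$ for $a\in H^*$, every cubic form can be written uniquely as $m=m_0+3aQ$ with $m_0\in\mathcal H$. We obtain an isomorphism
\[
W(Z)\cong\mathcal H\oplus H^*,\qquad [m,P]\longmapsto(m_0,\,P-3\sigma a),
\]
which is equivariant under the isometries of $Q$. As $b\geq3$, the two summands are non-isomorphic absolutely irreducible representations of the Lie algebra $\mathfrak{so}(Q)$.

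Let $S\subset W(Z)$ be the span of the classes of smooth bundles. Conjugating loops shows that $S$ is invariant under orientation-preserving diffeomorphisms of $Z$. Let $u,u'$ be the standard basis of $H^2(S^2\times S^2)$. For $v,w\in H$, write $v\wedge w$ for the endomorphism
\[
\xi\longmapsto(\xi\cdot v)w-(\xi\cdot w)v.
\]
Wall \cite{Wa64} proved that for every $w\in H^2(X;\Z)$ of even square, the unipotent isometries $\exp(u\wedge w)$ and $\exp(u'\wedge w)$ are induced by diffeomorphisms of $Z$. A subspace that is invariant under a unipotent map is invariant under its logarithm. Hence $S$ is invariant under $u\wedge w$ and $u'\wedge w$ for all $w\in H^2(X;\Q)$.

These elements generate $\mathfrak{so}(Q)$. Indeed, the bracket of $u\wedge w$ and $u'\wedge w'$ is $\pm w\wedge w'\pm(w\cdot w')\,u\wedge u'$. Taking $w=w'$ of non-zero square gives $u\wedge u'$, and then all $w\wedge w'$ follow. Thus $S$ is a subrepresentation, and it suffices to find an element of $S$ with non-zero components in both summands.

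Apply Lemma~\ref{lem:move} with $X_1=X$, $X_2=S^2\times S^2$ and any $\ell\neq0$. We get the class $[3\ell Q_2,0]$. Since $\Delta(\ell Q_2)=4\ell$, we have $a=\frac2{b+2}\ell$. The two components of this class are therefore
\[
3\ell\Bigl(Q_2-\frac{2}{b+2}\,Q\Bigr)\qquad\text{and}\qquad-\frac{6\sigma}{b+2}\,\ell .
\]
The first is non-zero because $Q_2$ is degenerate on $H$ while $Q$ is not. The second is non-zero because $\sigma\neq0$. Hence $S=W(Z)$.
\end{proof}

\end{document}
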